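\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{def*}{Definition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\ol}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\sa}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Correspondences and product-free sets in special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

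\begin{abstract}
We prove that for large $n$ and every $q$ the largest product-free subset of $\SL_n(q)$ has density $q^{-\lfloor (n-1)/2\rfloor}$, up to absolute constants, and that every large product-free set is close to an explicit one. The same holds over finite local rings. We also show that Gowers's upper bound is attained, up to a constant, by $\PSL_4(q)$. The proof combines the classification of representations of small degree with a moment inequality obtained from correspondences.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

A subset of a finite group $G$ is \emph{product-free} if it contains no $a,b,c$ with $ab=c$. Let $\alpha(G)$ be the largest density of such a subset. Babai and S\'os \cite{BS} asked how small $\alpha(G)$ can be. There are two general estimates, due to Kedlaya \cite{Ke97} and Gowers \cite{Go} respectively:
\begin{equation}\label{eq:known}
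c\,m(G)^{-1/2}\le \alpha(G)\le d(G)^{-1/3}.
\end{equation}
Here $c>0$ is absolute, $m(G)$ is the least index of a proper subgroup, and $d(G)$ is the least dimension of a non-trivial irreducible representation. The gap between the exponents is discussed in \cite{Ke09}. For alternating groups the lower bound is the correct one \cite{Eb,KLM}. For $\SL_n(q)$ both $m$ and $d$ have order $q^{n-1}$, and to our knowledge neither exponent has been improved. This leaves three questions.
\begin{enumerate}
\item[(a)] What is the order of magnitude of $\alpha(\SL_n(q))$?
\item[(b)] What do large product-free subsets of $\SL_n(q)$ look like?
\item[(c)] Is the lower bound in \eqref{eq:known} sharp for all finite simple groups? Is the upper bound ever sharp for a family of them?
\end{enumerate}
We answer (a) and (b) for all large $n$, uniformly in $q$, and we answer (c).

\smallskip

Our approach shares its use of correspondences with the work of Crisp, Meir and Onn \cite{CMO}. They attach to each irreducible representation of the automorphism group of a finite module the smallest functor through which it can be seen. They control the resulting strata by spanning the intertwiners with correspondences and factoring these through subquotients. In our problem only the trivial representation and the stratum of the simple functor contribute to the count of products. We bound the moments of functions in that stratum by expanding them over correspondences, and by splitting each correspondence into a subobject and a quotient.

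\smallskip

Throughout, $R$ is a finite commutative local ring with residue field $\F_q$, and $G=\SL_n(R)$. The group $G$ acts on $V=\F_q^n$ by reduction. We write $\mu$ for the uniform probability measure on $G$, and
\[
X=V\smallsetminus\{0\},\qquad t=q^n,\qquad N=(t-1)/(q-1).
\]

\subsection{Main results}
The answer to (a) depends on the parity of $n$.

\begin{thmABC}\label{thm:A}
There is an absolute constant $n_0$ such that for all $n\ge n_0$ and all $R$,
\[
\tfrac1{40}\,q^{-\lfloor (n-1)/2\rfloor}\le \alpha(\SL_n(R))\le 500\,q^{-\lfloor (n-1)/2\rfloor}.
\]
The same bounds hold for $\PSL_n(q)$. The lower bound holds for all $n\ge3$.
\end{thmABC}

For even $n$ this exceeds the lower bound in \eqref{eq:known} by a factor of order $\sqrt q$. The upper bound is deduced from a description of all product-free sets in terms of the following construction of \cite{Ke97}.

\begin{def*}[Kedlaya sets]
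For $x\in X$ and $I\subseteq X$ let
\[
K(x,I)=\{g\in G\mid gx\in I,\ gI\cap I=\varnothing\}.
\]
A Kedlaya set is the image of some $K(x,I)$ under one of the maps $g\mapsto g,\ g^{-1},\ g^{T},\ (g^{T})^{-1}$.
\end{def*}

If $a,b\in K(x,I)$ then $bax\in bI$, so $bax\notin I$. Hence Kedlaya sets are product-free.

\begin{thmABC}\label{thm:B}
Let $n\ge n_0$. For every product-free $A\subseteq G$ there is a Kedlaya set $K$ with
\[
\mu(A\smallsetminus K)\le 6\,t^{-0.501}.
\]
\end{thmABC}

In particular $\alpha(G)$ equals the largest measure of a Kedlaya set up to a factor $1+O(t^{-0.001})$.

The analytic input is an inequality of Rosenthal type. Fix a non-trivial additive character $\psi$ of $\F_q$ and put $W=V\oplus V$. For $b:W\to\mathbb C$ and $\zeta\in W^*$ define
\[
\Phi_b(g)=\sum_{x\in V}b(x,gx),\qquad \hat b(\zeta)=t^{-1}\sum_{w\in W}b(w)\psi(\zeta(w)),
\]
\[
[b]=\max\Bigl\{\|b\|_\infty,\ \|\hat b\|_\infty,\ \Bigl(t^{-1}\sum_w|b(w)|^2\Bigr)^{1/2}\Bigr\}.
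\]

\begin{thmABC}\label{thm:C}
If $b$ is real, $\ell$ is even and $2\le\ell<n$, then $\bigl(\E_g\,\Phi_b(g)^\ell\bigr)^{1/\ell}\le 2q^{3\ell}\,[b]$.
\end{thmABC}

Question (c) is settled already in rank three.

\begin{thmABC}\label{thm:D}
As $q\to\infty$ we have $(\frac14-o(1))\,q^{-1}\le\alpha(\PSL_4(q))\le q^{-1}$. Thus $\alpha$ has the order of $d^{-1/3}$, and of $m^{-1/3}$, for these groups.
\end{thmABC}

We make no attempt to optimise $n_0$. Our upper bound says nothing new about small $n$, and in particular about $\PSL_2(q)$.

\subsection{Context and related works}

\subsubsection{Product-free sets}
Eberhard \cite{Eb} determined $\alpha(A_n)$ up to logarithmic factors. Keevash, Lifshitz and Minzer \cite{KLM} found the extremal sets for large $n$. We borrow two ideas from these papers. One is that the negative part of the count of products can be bounded using non-negativity of transition probabilities. The other is to separate the cosets of point stabilisers on which the set is unusually dense. Linear groups have two families of such cosets, and the images of vectors are linearly dependent. This dependence is the source of the parity phenomenon. Bounds for $\SL_n(\mathbb Z_p)$ by Gowers's method appear in \cite{BM}.

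\subsubsection{Representation theory}
Over a field, the stratification of \cite{CMO} is the tensor rank filtration of Gurevich and Howe \cite{GH}, and the correspondences go back to Knop \cite{Kn}. Evra, Kindler and Lifshitz \cite{EvKL} combined tensor rank with the hypercontractive inequality of \cite{ElKL}. They obtained bounds for product-free sets that are \emph{global}, that is, not concentrated on cosets of stabilisers. The extremal sets are far from global. Theorem~\ref{thm:C} is a relative of the degree one case of their inequalities, with a different proof.

\section{Correspondences and a proof of Theorem \ref{thm:C}}

\subsection{Orbits of tuples}
A subspace $C\subseteq\F_q^\ell$ defines a subfunctor $U\mapsto C\ot U$ of $U\mapsto U^\ell$. Its value $C\ot W\subseteq V^\ell\oplus V^\ell$ is a correspondence from $V^\ell$ to itself. For $\mathbf x\in V^\ell$ let $C(\mathbf x)$ be the annihilator of the space of linear relations among $x_1,\dots,x_\ell$. It is the smallest $C$ with $\mathbf x\in C\ot V$.

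The group $G$ is transitive on linearly independent $r$-tuples for $r<n$. So for $\ell<n$,
\begin{equation}\label{eq:orbit}
\mu\{g\mid g\mathbf x=\mathbf y\}=\frac{1[C(\mathbf x)=C(\mathbf y)]}{\prod_{i<r}(t-q^i)},\qquad r=\dim C(\mathbf x).
\end{equation}

\subsection{The contribution of one correspondence}
The quantity $[b]$ does not change when $b$ is multiplied by a character of $W$. It is symmetric in $b$ and $\hat b$, since the transform is unitary.

\begin{lemma}\label{lem:one}
Let $C\subseteq\F_q^\ell$ have dimension $r$, and let $b_1,\dots,b_\ell:W\to\mathbb C$ satisfy $[b_i]\le1$. Then
\[
\Bigl|\,t^{-r}\sum_{\mathbf w\in C\ot W}\ \prod_{i=1}^\ell b_i(w_i)\Bigr|\le1 .
\]
\end{lemma}

\begin{proof}
An information set of $C$ is a set $T$ of coordinates such that the projection $C\to\F_q^T$ is bijective. Suppose first that $C$ has disjoint information sets $T_1,T_2$. Bound the factors outside $T_1\cup T_2$ by $1$ and apply Cauchy--Schwarz. This gives
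\begin{equation}\label{eq:cs}
\sum_{\mathbf w\in C\ot W}\prod_i|b_i(w_i)|\le\prod_{i\in T_1\cup T_2}\Bigl(\sum_w|b_i(w)|^2\Bigr)^{1/2}\le t^{r}.
\end{equation}

Suppose next that $C^\perp$ has two disjoint information sets. For any $\mathbf w_0\in W^\ell$, Poisson summation gives
\begin{equation}\label{eq:poisson}
t^{-r}\sum_{\mathbf w\in\mathbf w_0+C\ot W}\prod_ib_i(w_i)=t^{-(\ell-r)}\sum_{\boldsymbol\zeta\in C^\perp\ot W^*}\psi(-\boldsymbol\zeta(\mathbf w_0))\prod_i\hat b_i(\zeta_i).
\end{equation}
By \eqref{eq:cs} for $C^\perp$ and the $\hat b_i$, this has absolute value at most $1$.

In general, Lemma~\ref{lem:matroid} provides a set $T$ of coordinates and an exact sequence $0\to C'\to C\to C_T\to0$. Here $C_T\subseteq\F_q^T$ is the projection of $C$ and $C'\subseteq\F_q^{T^c}$ is its kernel, and both $C_T$ and $C'^\perp$ have two disjoint information sets. Fix $(w_i)_{i\in T}\in C_T\ot W$. The other coordinates then run over a coset of $C'\ot W$, so by \eqref{eq:poisson} the sum over them is at most $t^{\dim C'}$ in absolute value. Now apply \eqref{eq:cs} to $C_T$.
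\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $[b]=1$. By \eqref{eq:orbit},
\[
\E\,\Phi_b^\ell=\sum_C\frac1{\prod_{i<\dim C}(t-q^i)}\sum_{C(\mathbf x)=C(\mathbf y)=C}\ \prod_ib(x_i,y_i).
\]
Let $\operatorname{M\ddot ob}$ be the M\"obius function of the lattice of subspaces. Then
\[
1[C(\mathbf x)=C]=\sum_{C'\subseteq C}\operatorname{M\ddot ob}(C',C)\,1[\mathbf x\in C'\ot V],
\]
and $\sum_{C'}|\operatorname{M\ddot ob}(C',C)|=\prod_{i<\dim C}(1+q^i)\le q^{\ell^2}$. Moreover $1[\mathbf x\in C'\ot V]$ is the average of $\prod_i\psi(\xi_i(x_i))$ over $\boldsymbol\xi\in C'^\perp\ot V^*$.

Expand in this way in both $\mathbf x$ and $\mathbf y$. The inner sum becomes a linear combination, of total absolute weight at most $q^{2\ell^2}$, of sums over $C\ot W$ as in Lemma~\ref{lem:one}. In each of them every $b_i$ is $b$ times a character. There are at most $q^{\ell^2}$ subspaces $C$, and $\prod_{i<r}(t-q^i)\ge t^r/4$. Hence $\E\,\Phi_b^\ell\le4q^{3\ell^2}$.
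\end{proof}

\section{The lowest strata and the count of products}\label{sec:count}

In this section and in Section~\ref{sec:proofs}, $n$ is larger than a suitable absolute constant and $\delta=0.001$. We write $Y\lesssim Z$ if $Y\le q^{c}Z$ for an absolute constant $c$. Such factors, and also $\log t$, are smaller than any fixed positive power of $t$ once $n$ is large, uniformly in $q$. Matrices carry the Hilbert--Schmidt norm.

\subsection{Small representations}
The permutation representation $\mathbb CX$ comes from the simple functor $F(M)=M/\m M$, where $\m$ is the maximal ideal of $R$. As in \cite{CMO}, it is decomposed by $\Aut(F)=\F_q^\times$.

\begin{lemma}\label{lem:gap}
The representation $\mathbb CX$ is multiplicity free. Its constituents are the trivial representation, one of dimension $N-1$, and $q-2$ of dimension $N$. Every other irreducible representation of $G$ has dimension at least $q^{2n-6}$.
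\end{lemma}

\begin{proof}
Decompose $\mathbb CX$ under $\F_q^\times$ and split off the constants. This gives $q$ summands of the stated dimensions. They are irreducible and pairwise non-isomorphic, because $G$ has $q$ orbits on $X\times X$.

For representations of $\SL_n(q)$, the last assertion is a weak form of the classification of small degrees by Tiep and Zalesskii \cite{TZ}. Suppose that $\pi$ does not factor through $\SL_n(q)$. Let $j\ge1$ be maximal such that the congruence subgroup of level $\m^j$ acts non-trivially. It acts through $\mathfrak{sl}_n(\F_q)\ot\m^j/\m^{j+1}$. So $\pi$, restricted to some copy of $\mathfrak{sl}_n(\F_q)$, contains the whole $G$-orbit of a character $Y\mapsto\psi(\tr YZ)$ with $Z$ non-scalar.

The centraliser algebra of $Z$ has dimension at most $n^2-2n+2$. Hence the $\GL_n(q)$-class of $Z$ has at least $q^{2n-2}/4$ elements. Passing to $\SL_n(q)$ and working modulo scalars costs a factor of at most $q^2$.
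\end{proof}

\begin{definition}
A set $B\subseteq G$ is \emph{substantial} if $\mu(B)\ge t^{-1/2-2\delta}$. We write $P_B$ for the uniform probability measure on $B$, and for $x,y\in X$ we put
\[
M_B(y,x)=P_B(gx=y),\qquad \ol M_B(y,x)=M_B(y,x)-\tfrac1{t-1}.
\]
For real matrices indexed by $X$, let
\[
\tau(Q_1,Q_2,Q_3)=\sum_{x,y,z}Q_1(y,x)\,Q_2(z,y)\,Q_3(z,x).
\]
\end{definition}

The matrix $M_B$ is doubly stochastic, and $|\tau(Q_1,Q_2,Q_3)|\le\|Q_1\|\,\|Q_2\|\,\|Q_3\|$.

\begin{proposition}\label{prop:count}
If $B$ is substantial then $\|\ol M_B\|^2\lesssim t^{-0.498}$. If $B_1,B_2,B_3$ are substantial subsets of a product-free set, then
\[
\bigl|1+N\tau(\ol M_{B_1},\ol M_{B_2},\ol M_{B_3})\bigr|\le t^{-0.2}.
\]
\end{proposition}

\begin{proof}
Let $\pi(B)$ be the average of $\pi(g)$ over $B$. Parseval's identity reads $\sum_\pi\dim\pi\,\|\pi(B)\|^2=1/\mu(B)$. Since $\ol M_B$ is the direct sum of the $\pi(B)$ over the non-trivial constituents of $\mathbb CX$, the first claim follows.

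As $B_2B_1\cap B_3=\varnothing$, we have
\[
0=\sum_\pi\dim\pi\,\tr\bigl(\pi(B_2)\pi(B_1)\pi(B_3)^*\bigr).
\]
The trivial representation contributes $1$. The other constituents of $\mathbb CX$ contribute $N\tau$, up to an error of at most $\prod_i\|\ol M_{B_i}\|$ caused by the one of dimension $N-1$. For each remaining $\pi$ we have $\|\pi(B_1)\|^2\le q^{6-2n}/\mu(B_1)$. By Cauchy--Schwarz these contribute at most $q^{3-n}\prod_i\mu(B_i)^{-1/2}\lesssim t^{-0.247}$ in total.
\end{proof}

\subsection{Dictators}
A \emph{vector dictator} is a set $D(x,y)=\{g\mid gx=y\}$ with $x,y\in X$. Its \emph{source} and \emph{target} are the lines $\sa x$ and $\sa y$. It arises from exactly $q-1$ pairs $(x,y)$. A \emph{covector dictator} is a set $\{g\mid\eta g=\xi\}$ with $\xi,\eta\in V^*$ non-zero. The automorphism $g\mapsto(g^T)^{-1}$ exchanges the two types.

Every dictator has measure $1/(t-1)$, and distinct dictators satisfy
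\begin{equation}\label{eq:two}
\mu(D\cap D')\lesssim t^{-2}.
\end{equation}
For dictators of the same type this follows from \eqref{eq:orbit}. For different types it holds because each orbit of the stabiliser of $x$ on non-zero covectors has at least $t/q-1$ elements.

Apply H\"older's inequality and Theorem~\ref{thm:C} with $\ell=1000$. For substantial $B$ and real $b$ we obtain
\begin{equation}\label{eq:holder}
\bigl|\E_{g\in B}\Phi_b(g)\bigr|\le\mu(B)^{-1/\ell}\cdot2q^{3\ell}[b]\le t^{\delta}[b].
\end{equation}
We extend functions on $X\times X$ by zero to $W$.

\begin{lemma}\label{lem:few}
Let $B$ be substantial and $\kappa\ge t^{-0.9}$. At most $2t^\delta/\kappa$ dictators satisfy $P_B(D)\ge\kappa$.
\end{lemma}

\begin{proof}
Let $b$ be the indicator of the set of pairs with $M_B(y,x)\ge\kappa$, and let $\nu t$ be the size of this set. Then $[b]\le\max(1,\nu)$, so \eqref{eq:holder} gives $\kappa\nu t\le t^\delta\max(1,\nu)$. This forces $\nu<1$, and hence $\nu t\le t^\delta/\kappa$. Covector dictators are treated by symmetry.
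\end{proof}

\begin{lemma}\label{lem:light}
Let $B$ be substantial, $\kappa\ge t^{-0.9}$ and $H\subseteq X\times X$. Assume that
\begin{enumerate}
\item $M_B\ge1/(t-1)$ on $H$, and the entries of $M_B$ on $H$ have sum at most $q$;
\item $M_B\le\kappa$ outside $H$, and $P_B(D)\le\kappa$ for every covector dictator $D$.
\end{enumerate}
Write $\ol M_B=S+L$, with $S$ supported on $H$ and $L$ on its complement. Then $\|L\|^2\lesssim t^\delta\kappa$.
\end{lemma}

\begin{proof}
Put $b(x,y)=tL(y,x)$ and $\omega=t\|L\|^2=t^{-1}\sum b^2$. Clearly $\|b\|_\infty\le t\kappa$. For $\xi,\eta\in V^*$,
\[
\sum_{x,y\in X}\ol M_B(y,x)\,\psi(\eta(y)-\xi(x))=t\bigl(P_B(\eta g=\xi)-P_G(\eta g=\xi)\bigr).
\]
This vanishes if $\xi$ or $\eta$ is zero, and otherwise has absolute value at most $t\kappa$. The entries of $S$ are non-negative with sum at most $q$. Therefore $\|\hat b\|_\infty\le t\kappa+q$.

The entries of $\ol M_B$ sum to zero, so
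\[
\E_{g\in B}\Phi_b(g)=t\sum L\cdot M_B=\omega-\tfrac t{t-1}\sum S\ge\omega-2q .
\]
By \eqref{eq:holder}, $\omega\le2q+t^\delta\max(t\kappa+q,\sqrt\omega)$. Hence $\omega\lesssim t^{1+\delta}\kappa$.
\end{proof}

\section{The measure of Kedlaya sets}\label{sec:kedlaya}

In this section a plane is a two-dimensional linear subspace, and
\[
e=q^{-\lfloor(n-1)/2\rfloor}.
\]

\subsection{The construction}

\begin{proposition}\label{prop:lower}
For $n\ge3$ there are $x\in X$ and a set $I$, stable under $\F_q^\times$, with $\mu(K(x,I))\ge e/40$. For even $n$ one can achieve $(\frac14-o(1))e$ as $q\to\infty$.
\end{proposition}

\begin{proof}
Fix a subspace $U$ of dimension $k=\lfloor n/2\rfloor+1$ and a non-zero $x\in U$. Note that $q^{k-n}=e$. Let $y\in U$ be non-zero. For $g$ uniform in $D(x,y)$, the space $gU/\sa y$ is a uniformly random subspace of $V/\sa y$ of dimension $k-1\ge n-k$. So $gU+U=V$ with probability at least $\prod_{i\ge1}(1-q^{-i})>0.28$.

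For odd $n$ take $I=U\smallsetminus\sa x$. If $gx\in I$ and $gU+U=V$, then $gU\cap U=\sa{gx}$, and this line does not meet $gI$. Hence $\mu(K(x,I))\ge0.28\,(q^k-q)/(t-1)\ge0.14\,e$.

For even $n$, there are at least three planes in $U$ containing $x$. Choose a set $\Lambda$ consisting of half of them, rounded down, and let $\rho$ be its proportion. Let $I$ be the union of the planes in $\Lambda$, with $\sa x$ removed. Thus $|I|=\rho(q^k-q)$.

Let $y\in I$, and condition on $g\in D(x,y)$ and $gU+U=V$. Then $U\cap g^{-1}U$ is a plane containing $x$. It is uniformly distributed among such planes in $U$, as one sees by multiplying $g$ on the right by the stabiliser of $x$ and $U$. If it is not in $\Lambda$, then $gI\cap U=\varnothing$. Therefore
\[
\mu(K(x,I))\ge\rho(1-\rho)\,\frac{q^k-q}{t-1}\prod_{i\ge1}(1-q^{-i}).
\]
Finally $\rho(1-\rho)\ge2/9$, and $\rho\to1/2$ as $q\to\infty$.
\end{proof}

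\subsection{The upper bound}

\begin{lemma}\label{lem:cheb}
Let $n\ge5$, let $x,y\in X$, and let $I\subseteq X$ have size $s\ge4q$. Suppose that $I_2\subseteq I\smallsetminus\sa y$ has at least $s/2$ elements, at most $k$ of which lie in any one plane containing $y$. Then for $g$ uniform in $D(x,y)$,
\[
\Pr\Bigl(|gI\cap I|\le\frac{s^2}{8t}\Bigr)\le\frac{16kt}{s^2}+\frac{8q^2}t.
\]
One may always take $I_2=I\smallsetminus\sa y$ and $k=q^2$.
\end{lemma}

\begin{proof}
Let $I_1=I\smallsetminus\sa x$ and $Z=|gI_1\cap I_2|$. The mean of $Z$ is $\lambda=|I_1||I_2|/(t-q)\ge s^2/(4t)$.

Write $\E Z^2$ as a sum over pairs $v,v'\in I_1$. The pairs with $x,v,v'$ independent contribute at most $\lambda^2(t-q)/(t-q^2)$. If $v'\in\sa{x,v}$ then $gv'\in\sa{y,gv}$, so the other pairs contribute at most $k\lambda$. The variance is thus at most $k\lambda+2\lambda^2q^2/t$. Apply Chebyshev's inequality to the event $Z\le\lambda/2$.
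\end{proof}

The gain for odd $n$ comes from the next lemma. It combines a random projection with the standard variance bound for incidences; compare \cite{Vi}.

\begin{lemma}\label{lem:rich}
Let $I\subseteq X$ have size $s=\sigma q^j$, where $j\ge2$ is an integer and $1\le\sigma\le q$. Call a plane \emph{rich} if it contains at least $4q\sigma$ elements of $I$. Then at most $32s^2/\sigma$ ordered pairs of elements of $I$ span a rich plane.
\end{lemma}

\begin{proof}
Let $\phi:V\to\F_q^{j+1}$ be a uniformly random linear map. For a line $p\subseteq\F_q^{j+1}$, let $w(p)$ be the number of $v\in I$ with $0\ne\phi(v)\in p$. For a plane $P\subseteq\F_q^{j+1}$, let $Y(P)=\sum_{p\subset P}w(p)$. The mean $\ol Y$ of $Y$ over all planes is at most $(q+1)sq^{-j}\le2q\sigma$.

Each line lies in $r=(q^j-1)/(q-1)$ planes, and two distinct lines lie in exactly one. There are $r(qr+1)/(q+1)\le r^2$ planes. It follows that
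\[
\sum_PY(P)^2\le r\sum_pw(p)^2+\Bigl(\sum_pw(p)\Bigr)^2,\qquad \sum_P\ol Y^2\ge\Bigl(\sum_pw(p)\Bigr)^2 .
\]
Consequently
\[
\sum_{Y(P)\ge4q\sigma}Y(P)^2\le4\sum_P(Y(P)-\ol Y)^2\le8q^{j-1}\sum_pw(p)^2 .
\]
Counting dependent and independent pairs in $I$ separately gives $\E\sum_pw(p)^2\le qs+s^2q^{-j}\le2qs$. So the left side has expectation at most $16s^2/\sigma$.

A pair spanning a rich plane has independent images with probability at least $1/2$. When it does, it is counted by the left side.
\end{proof}

\begin{proposition}\label{prop:upper}
For $n\ge5$, every Kedlaya set has measure at most $400\,e$.
\end{proposition}

\begin{proof}
Let $K=K(x,I)$ and $s=|I|$. Trivially $\mu(K)\le2s/t$. If $s\ge4q$, summing Lemma~\ref{lem:cheb} over $y\in I$ gives
\[
\mu(K)\le32q^2/s+16q^2/t\le 32q^2/s+16e .
\]
For even $n$ we have $e=q/\sqrt t$. Use the first bound when $s\le q\sqrt t$ and the second otherwise.

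For odd $n$ put $j=(n+1)/2$ and $s=\sigma q^j$, so that $e=q^j/t=q^{1-j}$. The two bounds above deal with $\sigma\le1$ and $\sigma\ge q$. In the remaining range, call $y\in I$ \emph{exceptional} if it spans a rich plane with at least $s/4$ elements of $I$. By Lemma~\ref{lem:rich} there are at most $128q^j$ such $y$. Their dictators $D(x,y)$ have total measure at most $256e$.

For any other $y\in I$, let $I_2$ consist of those $z\in I\smallsetminus\sa y$ for which $\sa{y,z}$ is not rich. Then $|I_2|\ge s/2$, and Lemma~\ref{lem:cheb} applies with $k=4q\sigma$. These $y$ contribute at most $128q\sigma/s+16q^2/t\le144e$.
\end{proof}

\section{Heavy dictators and proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

Until \S\ref{subsec:end} we fix a product-free set $A$ with
\begin{equation}\label{eq:range}
t^{-1/2-\delta}\le\mu(A)\le t^{-1/2+\delta},
\end{equation}
and we put $\gamma=t^{-0.02}$. For substantial $B\subseteq A$ we have $P_B\le t^{3\delta}P_A$.

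\subsection{A partition}
Call a dictator \emph{heavy} if $P_A(D)\ge t^{-0.69}$, and \emph{visible} if $P_A(D)\ge t^{-0.78}$. Partition $A$ into the following four sets.
\begin{itemize}
\item $A_0$ consists of the elements that lie in no heavy dictator.
\item $A_1$ consists of those that lie in a heavy vector dictator and in no other visible dictator.
\item $A_2$ is defined in the same way using covector dictators.
\item $A_3$ consists of those that lie in a heavy dictator and in a second visible one.
\end{itemize}

\begin{lemma}\label{lem:03}
Neither $A_0$ nor $A_3$ is substantial.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:few} and \eqref{eq:two}, $\mu(A_3)\lesssim t^{0.691+0.781-2}=t^{-0.528}$.

Suppose that $A_0$ is substantial. Lemma~\ref{lem:light} applies to it with $H=\varnothing$ and $\kappa=t^{-0.687}$. Thus $N\|\ol M_{A_0}\|^3\lesssim t^{-0.029}$, which contradicts Proposition~\ref{prop:count}.
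\end{proof}

Let $B\subseteq A_1$ be substantial. Let $H$ be the set of pairs whose dictator is heavy and at which $M_B\ge1/(t-1)$. Each element of $B$ lies in exactly one heavy dictator, so the entries of $M_B$ on $H$ have sum at most $q-1$. A dictator that meets $B$ is either a heavy vector dictator or is not visible. Hence Lemma~\ref{lem:light} applies with $\kappa=t^{-0.777}$, and we obtain
\begin{equation}\label{eq:split}
\ol M_B=S+L,\qquad S\ge0,\qquad L\ge-\tfrac1{t-1},\qquad\|L\|^2\lesssim t^{-0.776}.
\end{equation}
Together with Proposition~\ref{prop:count}, this gives, for every substantial $E$,
\begin{equation}\label{eq:negl}
N\,\|\ol M_E\|\,\|L\|^2\lesssim t^{-0.025}.
\end{equation}

\subsection{Concentration on one line}
For a line $p\subseteq V$, let $o(p)$ be the proportion of elements of $A_1$ whose heavy dictator has source $p$. Define $i(p)$ in the same way using targets. Both functions have sum $1$.

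\begin{proposition}\label{prop:star}
If $A_1$ is substantial, then $\max(o(p),i(p))\ge1-11\gamma$ for some line $p$.
\end{proposition}

\begin{proof}
Use \eqref{eq:split} with $B=A_1$, and expand $\tau(\ol M_B,\ol M_B,\ol M_B)$ into eight terms. The term $\tau(S,S,S)$ is non-negative. The terms with at least two factors $L$ are bounded by \eqref{eq:negl}, since $\|S\|,\|L\|\le\|\ol M_B\|$.

We have $\sum_yS(y,x)\le o(\sa x)$ and $\sum_xS(y,x)\le i(\sa y)$. The sign conditions in \eqref{eq:split} therefore give
\[
N\tau(S,S,L)\ge-\sum_pi(p)o(p),\quad N\tau(S,L,S)\ge-\sum_po(p)^2,\quad N\tau(L,S,S)\ge-\sum_pi(p)^2 .
\]
By Proposition~\ref{prop:count},
\[
\sum_p\bigl(o(p)^2+i(p)^2+i(p)o(p)\bigr)\ge1-\gamma .
\]

Let $\mathcal L$ be the set of lines with $\max(o(p),i(p))\ge\gamma$. Then $|\mathcal L|\le2/\gamma$, and the lines outside $\mathcal L$ contribute at most $3\gamma$ to the sum. The dictators with source and target both in $\mathcal L$ cover a proportion $\lesssim\gamma^{-2}t^{-0.498}$ of $A_1$, which is less than $\gamma$. So the numbers $o(p),i(p)$ with $p\in\mathcal L$, listed as $a_1,a_2,\dots$, have sum at most $1+\gamma$. Hence
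\[
1-4\gamma\le\sum_ja_j^2+\sum_{j<k}a_ja_k=\tfrac12\Bigl(\sum_j a_j^2+\bigl(\sum_j a_j\bigr)^2\Bigr)\le\tfrac12(1+\gamma)\bigl(\max_ja_j+1+\gamma\bigr).
\]
The claim follows.
\end{proof}

\subsection{Sets with a common source}\label{subsec:source}
Assume that $\mu(A_1)\ge t^{-1/2-\delta}$. Inversion exchanges sources and targets. So after replacing $A$ by $A^{-1}$ if necessary, there is $x\in X$ with $o(\sa x)\ge1-11\gamma$. Let $A_x$ be the set of elements of $A_1$ whose heavy dictator has source $\sa x$. It is substantial, and
\begin{equation}\label{eq:Ax}
\mu(A_1\smallsetminus A_x)\le t^{-1/2-\delta}.
\end{equation}

For substantial $B\subseteq A_x$ write $\ol M_B=S'+L'$, where $S'$ consists of the columns indexed by multiples of $x$, and $L'$ consists of the other columns. The set $H$ lies in the columns of $S'$. Hence $\|L'\|\le\|L\|$, and \eqref{eq:negl} holds for $L'$.

\begin{lemma}\label{lem:A2}
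The set $A_2$ is not substantial.
\end{lemma}

\begin{proof}
Suppose that it is. Take $B=A_x$, put $Q=\ol M_{A_2}$, and expand $\tau(Q,S'+L',S'+L')$. The term $N\tau(Q,L',L')$ is bounded by \eqref{eq:negl}.

No visible vector dictator meets $A_2$, so the entries of $M_{A_2}$ are at most $t^{-0.777}$. As $M_{A_2}$ is doubly stochastic, each row and each column of $Q$ has squared norm at most $t^{-0.777}$. The terms $\tau(Q,S',L')$ and $\tau(Q,L',S')$ involve only $q-1$ rows or columns of $Q$. After multiplication by $N$ they are therefore
\[
\lesssim t^{1-0.3885-0.249-0.388}=t^{-0.0255}.
\]
The term $\tau(Q,S',S')$ involves only $(q-1)^2$ entries of $Q$, so $N|\tau(Q,S',S')|\lesssim t^{1-0.777-0.498}$. Altogether $N|\tau(Q,\ol M_B,\ol M_B)|\le\gamma$, which contradicts Proposition~\ref{prop:count}.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $B\subseteq A_x$ and $E\subseteq A$ be substantial, and put $u(y)=P_B(gx=y)$. Then
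\[
(t-1)\,\E_{g\in E}\sum_{y\in X}u(y)u(gy)\le\gamma .
\]
\end{lemma}

\begin{proof}
The matrices $S'$ and $L'$ occupy different columns, so
\[
\tau(\ol M_B,\ol M_E,\ol M_B)=\tau(S',\ol M_E,S')+\tau(L',\ol M_E,L').
\]
The last term is bounded by \eqref{eq:negl}. The column of $S'$ indexed by $\lambda x$ is $y\mapsto u(\lambda^{-1}y)-1/(t-1)$. The matrix $\ol M_E$ commutes with the action of scalars and has zero row and column sums. Therefore
\[
N\tau(S',\ol M_E,S')=(t-1)\sum_{y,z}u(y)\ol M_E(z,y)u(z)=(t-1)\,\E_{g\in E}\sum_yu(y)u(gy)-1 .
\]
Now apply Proposition~\ref{prop:count}.
\end{proof}

Let $\beta(y)=(t-1)\,\mu(A_x\cap D(x,y))$ be the relative density of $A_x$ in $D(x,y)$, and put
\[
I=\{y\in X\mid\beta(y)\ge t^{-5\delta}\}.
\]

\begin{lemma}\label{lem:final}
The sets $\{g\in A\mid gI\cap I\ne\varnothing\}$ and $\{g\in A_x\mid gx\notin I\}$ have measure less than $t^{-1/2-\delta}$.
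\end{lemma}

\begin{proof}
Take $B=A_x$, so that $u(y)=\beta(y)/((t-1)\mu(A_x))$. If $gI\cap I\ne\varnothing$, then by \eqref{eq:range}
\[
(t-1)\sum_yu(y)u(gy)\ge\frac{t^{-10\delta}}{(t-1)\mu(A_x)^2}\ge t^{-12\delta}>\gamma .
\]
By Lemma~\ref{lem:overlap}, the first set is not substantial.

Suppose that the second set has measure at least $t^{-1/2-\delta}$. The vectors $y$ with $\beta(y)<1/t$ account for measure at most $1/t$. Divide the other $y\notin I$ into $O(\log t)$ classes of the form $\beta_0/2\le\beta(y)<\beta_0$, with $\beta_0\le t^{-5\delta}$. For one class $J$, the set $B=\{g\in A_x\mid gx\in J\}$ is substantial. Then
\[
|J|\ge(t-1)\mu(B)/\beta_0\ge\tfrac12t^{1/2+3\delta},
\]
and the function $u$ attached to $B$ is at least $1/(2|J|)$ on $J$.

Apply Lemma~\ref{lem:overlap} with $E=B$, and then Markov's inequality. At least half of the elements of $B$ satisfy
\[
|gJ\cap J|\le8\gamma|J|^2/(t-1)\le|J|^2/(8t).
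\]
Summing Lemma~\ref{lem:cheb} over $y\in J$ gives $\mu(B)\lesssim1/|J|+1/t\lesssim t^{-1/2-3\delta}$. This is impossible, since $B$ is substantial.
\end{proof}

\subsection{Conclusion}\label{subsec:end}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $\mu(A)<t^{-1/2-\delta}$, take $K=\varnothing$. Assume next that \eqref{eq:range} holds. If $A_1$ and $A_2$ both have measure less than $t^{-1/2-\delta}$, then $K=\varnothing$ again works, by Lemma~\ref{lem:03}.

Otherwise, after applying $g\mapsto(g^T)^{-1}$ and inversion if necessary, we are in the situation of \S\ref{subsec:source}. The set $A\smallsetminus K(x,I)$ is covered by $A_0$, $A_2$, $A_3$, $A_1\smallsetminus A_x$ and the two sets of Lemma~\ref{lem:final}. By Lemmas~\ref{lem:03}, \ref{lem:A2} and \ref{lem:final} and by \eqref{eq:Ax}, each of the six has measure at most $t^{-1/2-\delta}$.

It remains to exclude $\mu(A)>t^{-1/2+\delta}$. By what we have shown and Proposition~\ref{prop:upper}, every product-free set satisfying \eqref{eq:range} has measure $\lesssim t^{-1/2}$. A product-free set of measure greater than $t^{-1/2+\delta}$ would have a subset of measure between $\frac12t^{-1/2+\delta}$ and $t^{-1/2+\delta}$, a contradiction.
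\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Theorem~\ref{thm:B} and Proposition~\ref{prop:upper} give $\alpha(G)\le400e+6t^{-0.501}\le500e$. Proposition~\ref{prop:lower} gives the lower bound. The sets constructed there are stable under the centre of $\SL_n(q)$, so they descend to $\PSL_n(q)$. Conversely, product-free subsets of $\PSL_n(q)$ lift to product-free subsets of $\SL_n(q)$ of the same density.
\end{proof}

\section{Examples}

\subsection{The groups $\PSL_4(q)$}
For $n=4$ the construction of Proposition~\ref{prop:lower} has a simple description in projective $3$-space. Fix a point $x$ on a projective plane $U$, and colour half of the lines of $U$ through $x$ red. Consider the elements $g$ with $gx\in U\smallsetminus\{x\}$ and $gU\ne U$. Keep those for which the line joining $x$ to $gx$ is red and the line $U\cap g^{-1}U$ is not. The resulting set is product-free and has density $(\frac14+o(1))/q$.

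\begin{proof}[Proof of Theorem \ref{thm:D}]
The lower bound is Proposition~\ref{prop:lower}. For large $q$ we have $d(\PSL_4(q))=q^3+q^2+q$ by \cite{TZ}, so \eqref{eq:known} gives the upper bound. Finally $d<m\le q^3+q^2+q+1$, by the action on projective points.
\end{proof}

\subsection{The groups $\SL_n(\mathbb Z/p^k)$}
For $n\ge n_0$, Theorem~\ref{thm:A} shows that $\alpha(\SL_n(\mathbb Z/p^k))$ has order $p^{-\lfloor(n-1)/2\rfloor}$, independently of $k$. Kedlaya sets are defined modulo $p$. So by Theorem~\ref{thm:B}, every product-free set lies, up to measure $6p^{-0.501n}$, in the preimage of a product-free subset of $\SL_n(p)$.

\appendix
\section{Background from matroid theory}

We use the following two theorems of Edmonds \cite{Ed1,Ed2}.

\begin{theorem}\label{thm:edmonds}
Let a matroid on a finite set $\Omega$ have rank function $r$.
\begin{enumerate}
\item It has two disjoint bases if and only if $|\Omega\smallsetminus T|\ge2(r(\Omega)-r(T))$ for all $T\subseteq\Omega$.
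\item The set $\Omega$ is a union of two independent sets if and only if $|T|\le2r(T)$ for all $T\subseteq\Omega$.
\end{enumerate}
\end{theorem}

A subspace $C\subseteq\F_q^\Omega$ defines a matroid in which $r(T)$ is the dimension of the projection $C_T\subseteq\F_q^T$. Its bases are the information sets of $C$, and their complements are the information sets of $C^\perp$. The next lemma is the familiar principal partition of this matroid.

\begin{lemma}\label{lem:matroid}
There is $T\subseteq\Omega$ with the following property. If $C'\subseteq\F_q^{\Omega\smallsetminus T}$ is the kernel of $C\to C_T$, then $C_T$ and $C'^\perp$ each have two disjoint information sets.
\end{lemma}

\begin{proof}
Choose $T$ maximising $|T|-2r(T)$. For $T'\subseteq T$, maximality gives $|T\smallsetminus T'|\ge2(r(T)-r(T'))$. So Theorem~\ref{thm:edmonds}(1) applies to $C_T$.

The matroid of $C'$ has rank function $T'\mapsto r(T\cup T')-r(T)$, and by maximality this is at least $|T'|/2$. By Theorem~\ref{thm:edmonds}(2), two information sets of $C'$ cover $\Omega\smallsetminus T$. Their complements are disjoint information sets of $C'^\perp$.
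\end{proof}

\end{document}
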